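\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\trho}{\tilde\rho}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Classification of the blow up rates for the critical Yang-Mills problem}
\author{Claude}
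\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper determines the rates at which finite energy solutions of
\begin{equation}\label{ym}
u_{tt}-u_{rr}-\frac1r u_r=\frac{2}{r^2}\,u(1-u^2)
\end{equation}
can concentrate a bubble. The equation is the Yang-Mills system on $\R^{4+1}$ with gauge group $SO(4)$, restricted to the potentials $A^{ij}_\mu=(\delta^i_\mu x^j-\delta^j_\mu x^i)r^{-2}(1-u)$. Dilations preserve its energy
\[
\int_0^\infty \big(u_t^2+u_r^2+r^{-2}(1-u^2)^2\big)\,r\,dr,
\]
and singularities form through concentration of the instanton
\[
Q(r)=\frac{1-r^2}{1+r^2}.
\]
We place the singularity at $t=0$, consider solutions on $0<t\le t_0$, and ask for which $\lambda(t)$ a solution can resemble $Q(\lambda(t)r)$ in the cone $r<t$.

Krieger, Schlag and Tataru \cite{KST} constructed such solutions with $\lambda=t^{-1}|\log t|^\beta$ for every $\beta>\frac32$. Rapha\"el and Rodnianski \cite{RR}, following \cite{BOS,RS}, found a stable regime with $\beta=\frac12$. The condition $\beta>\frac32$ reappears in the recent bubble trees \cite{JK,KP} for the closely related $2$-equivariant wave maps. In the opposite direction, the soliton resolution theorem of Jendrej and Lawrie \cite{JL} gives $t\lambda(t)\to\infty$, and Jendrej, Yin and Zhao \cite{JYZ} showed that a singular $k$-equivariant wave map, $k\ge2$, cannot leave smooth radiation behind. Rates are linked to the radiation in \cite{JLR} for $k=1$, and in \cite{P} for global solutions of \eqref{ym}. We know of no other finite time rates for \eqref{ym}, and of no sharper general restriction on them.

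We work with the length scale $\ell=1/\lambda$.

\begin{defi}
Let $\ell>0$ be continuous with $\ell(t)/t\to0$, and put $\eps=u-Q(r/\ell)$. A finite energy solution $u$ is a \emph{one bubble solution with scale $\ell$} if
\[
\int_0^t (u_t^2+\eps_r^2+r^{-2}\eps^2)\,r\,dr\to0\qquad(t\to0).
\]
More generally, $u$ \emph{has an outer bubble with scale $\ell$} if, for every $K$,
\[
\int_0^t u_t^2\,r\,dr\to0,\qquad \sup_{\ell/K\le r\le t}|\eps|\to0,\qquad \limsup_{t\to0}\,\sup_{r\le t}|u|\le1 .
\]
\end{defi}

By \cite[Theorem 1 and Remark 1.3]{JL}, a finite energy solution which blows up at $t=0$ is, in the cone and up to $o(1)$ in the energy norm, a superposition of finitely many instantons with separated scales $o(t)$ and zero velocity. Thus, up to sign, \emph{every} such solution has an outer bubble. This fact is not used in the proofs.

\begin{defi}
A positive function $L\in C^2(0,t_0]$ is \emph{admissible} if
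\begin{itemize}
\item[(A1)] $\int_0^{t_0}(L/t)^4\,dt/t<\infty$;
\item[(A2)] $\ddot L=t^{-2}aL-\nu$, where $\int_0^{t_0}a^2\,dt/t<\infty$ and $\nu\ge0$;
\item[(A3)] in this decomposition $\int_0^{t_0}\nu\,dt<\infty$.
\end{itemize}
\end{defi}

Two positive functions are comparable, written $\asymp$, if their ratio is bounded above and below near $t=0$.

\begin{theorem}\label{main}
a) The scale of every one bubble solution is comparable to an admissible function.

b) Every admissible function is comparable to the scale of a one bubble solution.

c) The scale of every outer bubble is comparable to a function satisfying {\rm(A1)} and {\rm(A2)}.
\end{theorem}

A large class of rates can be prescribed exactly. Let $S=t\partial_t+r\partial_r$.

\begin{theorem}\label{exact}
Let $h$ be locally absolutely continuous and suppose that
\begin{equation}\label{liou}
\int^\infty \big(h'(s)^2+e^{4h(s)}\big)\,ds<\infty .
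\end{equation}
Then there is a one bubble solution with scale $\ell=te^{h(|\log t|)}$. For $\lambda=t^{-1}|\log t|^\beta$ with $\beta>\frac14$, it can be chosen so that in the cone, for all $j\ge0$,
\[
|S^j\eps|\les|\log t|^{-\min(1,2\beta)},\qquad
\|\nabla_{t,r}S^j\eps\|_{L^2(r<t)}\les|\log t|^{\frac12-\min(1,2\beta)} .
\]
\end{theorem}

Say that a rate $\lambda$ \emph{occurs} if some solution has an outer bubble with scale comparable to $1/\lambda$.

\begin{corollary}\label{cor}
i) The rate $t^{-1}|\log t|^\beta$ occurs if and only if $\beta>\frac14$.

ii) The rate $t^{-1}\exp(|\log t|^\beta)$ occurs if and only if $0<\beta<\frac12$.

iii) Every rate which occurs satisfies $\log(t\lambda)=o(|\log t|^{1/2})$. In particular, no rate $t^{-1-\beta}$ occurs.

iv) If $t\lambda(t)$ is monotone, then $\lambda$ occurs if and only if $\lambda\asymp t^{-1}e^{-h(|\log t|)}$ for some $h$ satisfying \eqref{liou}.
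\end{corollary}

Monotonicity cannot be dropped in iv), see Remark~\ref{kick}. We make no claim about stability, or about the inner scales of a bubble tree. For $\beta>\frac32$ the pointwise bound in Theorem~\ref{exact} is that of \cite{KST}. The energy bound stated there is $|\log t|^{-1}$, while ours is $|\log t|^{-1/2}$. Note, however, that the term $(1-r/t)^{1/2}(|\log t|+|\log(1-r/t)|)^{-1}$ of their approximate solution already has a gradient of size $|\log t|^{-1/2}$ in $L^2(r<t)$.

Each condition expresses the finiteness of an energy. In (A1) it is the energy left behind by the tail of the bubble. The function $a$ describes radiation of frequency $1/t$, and $\nu$ is the pressure exerted by radiation of frequency up to $1/\ell$. The key to the necessity is that this pressure has a sign. For the construction we regard \eqref{ym} as an evolution in $r$, starting from the axis, so that no modulation equation has to be solved. Exchanging $t$ and $r$ is a classical device in one space dimension. The first corrector is, up to normalization, that of \cite{KST}. The factorization of the linearized operator and the Morawetz estimate for its repulsive partner come from \cite{RS,RR}. Quadratic corrections to modulation parameters are used in \cite{JL,JYZ}, and Lemma~\ref{selfsim} is an integrated version of the argument of \cite{CTZ,STZ1}.

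We use the standard Cauchy theory in the energy space \cite{STZ2,CKM}: local existence and uniqueness, the energy identity, finite speed of propagation, and continuation as long as no energy concentrates at $r=0$.

\section{The proof of the main theorem}

Throughout the paper $\gamma=\frac1{12}$ and
\[
s=|\log t|,\quad y=\log r,\quad b=\frac\ell t,\quad \rho=\frac{\dot\ell}\ell,\quad \xi=\frac r\ell,\quad x=\frac{\xi^2}{1+\xi^2}.
\]
Functions of $t$ are also viewed as functions of $s$, and $L^p$ refers to $ds$ near $s=\infty$. We write
\[
Q=Q(\xi)=1-2x,\qquad T=1+Q,\qquad \Phi=1-Q^2=2xT,\qquad \cL=\partial_y^2+2-6Q^2 .
\]
Then $x_y=xT$, $Q_y=-\Phi$, $\Phi_y=2Q\Phi$, and $\partial_t=-\rho\,\partial_y$ on functions of $\xi$. We fix a smooth nonincreasing cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Constants may depend on the given functions and on the order of differentiation. Their dependence on the small parameter $\kappa$ is indicated.

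The existence statements rest on the following result, proved in Sections~\ref{sec:ren} and~\ref{sec:side}.

\begin{proposition}\label{exist}
Let $\ell>0$ be smooth with $t^2\ddot\ell=(a-\alpha^2)\ell$, where $\alpha>0$ or $\alpha\equiv0$. Suppose that for some $m\in L^2$ with $|m_s|\le m/4$, and all $j\ge 0$,
\[
|\partial_s^j\ell|\les\ell,\qquad |\partial_s^j\alpha|\les\alpha\les1,\qquad |\partial_s^ja|+b^2+\alpha b^{1/2}\les m .
\]
Then there is a one bubble solution with scale $\ell$. If $\alpha\equiv0$, it satisfies $|S^j\eps|\les m$ in the cone and $\|\nabla_{t,r}S^j\eps\|_{L^2(r<t)}^2\les\int_s^\infty m^2$.
\end{proposition}

The necessity rests on the next two results, proved in Sections~\ref{sec:ric}--\ref{sec:led}.

\begin{proposition}\label{system}
Let $u$ have an outer bubble with scale $\ell$. Then $b\in L^4$ and
\begin{equation}\label{slow}
|\log\ell(s)-\log\ell(s')|\les1+|s-s'| .
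\end{equation}
Moreover, there are $C^1$ functions $\tau,L,q$ of $t$, with $\tau/t$, $\dot\tau$ and $L/\ell$ tending to $1$, such that
\begin{equation}\label{sys}
\frac{dL}{d\tau}=q+\frac{eL}{\tau},\qquad \frac{dq}{d\tau}=\frac{(a-\pi)L}{\tau^2}.
\end{equation}
Here $\pi\ge0$, $\int_s^{s+1}\pi\les1$, and for each $\kappa>0$ there is $m\in L^2$ with $|a|+|e|\le\kappa\pi+m$ for large $s$.
\end{proposition}

\begin{proposition}\label{cost}
For a one bubble solution, $\int_s^{s+1}b\pi\les b^3+d$ with $d\in L^1$.
\end{proposition}

To deduce the theorems we need an elementary lemma.

\begin{lemma}\label{ode}
If $L=te^{h(s)}$ satisfies {\rm(A2)}, then $h'$ is bounded and $(h')_-\in L^2$.
\end{lemma}

\begin{proof}
Since $t^2\ddot L/L=h''+h'^2-h'$, the function $g=h'$ obeys $g'\le g-g^2+a$. As $g-g^2\le1-g$, it is bounded above. If $g\le-1$ for all large $s$, then $(1/g)'\ge1-|a|$, which is absurd. So $g\ge-1$ along a sequence tending to infinity. Integrating $g'\le g+a$ backwards from this sequence gives $g(s)\ge-\int_s^\infty e^{s-s'}|a|\,ds'$.
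\end{proof}

We also need a smoothing operation. For large $s_0$ set
\[
\la F\ra(s)=\int_{s_0}^\infty\theta(s-s')F(s')\,ds',\qquad \theta(s)=1/\cosh(As).
\]
Then $|\partial_s^j\la F\ra|\les\la|F|\ra$. If $L$ satisfies \eqref{slow} and $A$ is large, then $\la L\ra\asymp L$ and $\la |F|L\ra\les L\,(e^{-|\cdot|}*|F|)$. Finally, $\partial_s$ commutes with the smoothing up to boundary terms which, with their derivatives, are $O(e^{-As})=O(e^{-s}L)$. Recall that $t^2\partial_t^2=\partial_s^2+\partial_s$.

\begin{proof}[Proof of Theorem~\ref{exact}]
Convolution with a bump function of integral one changes $h$ by $o(1)$. Afterwards all derivatives of $h$ are dominated by $e^{-|\cdot|/4}*|h'|$, formed with the original $h$. Apply Proposition~\ref{exist} with $\alpha=0$, $a=h''+h'^2-h'$ and $m=e^{-|\cdot|/4}*(|h'|+b^2)$. For $h=-\beta\log s$ no smoothing is needed, and we take $m=s^{-\min(1,2\beta)}$.
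\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
b) By Lemma~\ref{ode} an admissible $L$ satisfies \eqref{slow}. Put $\ell=\la L\ra$ and $\alpha^2=\la t^2\nu\ra/\ell$. Then
\[
t^2\ddot\ell+\alpha^2\ell=\la aL\ra+O(e^{-As}),\qquad \int b\alpha^2\,ds\les\int\nu\,dt<\infty,
\]
and the first identity shows that $\alpha\les1$. Hence Proposition~\ref{exist} applies with $m=e^{-|\cdot|/4}*(|a|+b^2+\alpha b^{1/2})$.

c) Use $\tau$ as the time variable, and $s=|\log\tau|$. The bounds in Propositions~\ref{system} and~\ref{cost} are unaffected. The system \eqref{sys} gives $\tau^2L_{\tau\tau}=(a-e-\pi)L-\partial_s(eL)$. Therefore $\tilde L=\la L\ra$ satisfies
\[
|\tau^2\tilde L_{\tau\tau}+\la\pi L\ra|\le C\kappa\la\pi L\ra+m_1\tilde L,\qquad m_1\in L^2 .
\]
For small $\kappa$ we obtain
\begin{equation}\label{two}
-2\la\pi L\ra-m_1\tilde L\le\tau^2\tilde L_{\tau\tau}\le m_1\tilde L .
\end{equation}
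Thus $\tilde L$ satisfies (A1) and (A2). Since $\tau/t\to1$, the function $\tilde L$ evaluated at $t$ is comparable to $\ell(t)$.

a) Proposition~\ref{cost} gives $\la\pi L\ra\les b^2\tilde L+\tau d_1$ with $d_1\in L^1$. So the left side of \eqref{two} is at least $-m_2\tilde L-C\tau d_1$, where $m_2=m_1+Cb^2\in L^2$. Let $\nu$ be the negative part of $\tilde L_{\tau\tau}+\tau^{-2}m_2\tilde L$. Then (A2) holds with $|a|\le m_2$, and $\nu\les d_1/\tau$ is integrable in $\tau$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
All existence claims follow from Theorem~\ref{exact}. If $\lambda$ occurs, Theorem~\ref{main}\,c) and Lemma~\ref{ode} give $\log(t\lambda)=-h+O(1)$ with $e^{4h}\in L^1$ and $(h')_-\in L^2$. By Cauchy-Schwarz, $-h(s)=o(s^{1/2})$. This proves i)--iii). In iv), $h$ is within a bounded distance of a nonincreasing function. Hence $h_1(s)=\min_{[s_0,s]}h$ equals $h+O(1)$, and $|h_1'|\le(h')_-$.
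\end{proof}

\begin{remark}\label{kick}
Let $\Gamma$ be smooth and concave, with $\Gamma(z)=\min(1,z)$ for $z\notin[\frac12,2]$. Put $t_k=e^{-k^{10}}$ and $L=e^{-s^{1/3}}\sum_ke^{k^2}t_k\Gamma(t/t_k)$. This function is admissible, with $\int\nu\les\sum e^{k^2-k^{10/3}}$. But $\log(L/t)$ changes by $k+O(1)$ over the interval $k^{10}-k\le s\le k^{10}$. So it is not within a bounded distance of any $h$ satisfying \eqref{liou}.
\end{remark}

\section{The renormalization step}\label{sec:ren}

Let $\ell,a,\alpha,m$ be as in Proposition~\ref{exist}. Note that $m$ and $b$ tend to zero. We write
\[
E[U]=r^2U_{tt}-U_{yy}-2U(1-U^2),\qquad \Box_Q=r^2\partial_t^2-\cL .
\]
In the cone we use the weight $k=x\,(T^\gamma+(r/t)^\gamma)$, which satisfies
\[
\Phi+b^{1/6}x+(r/t)^2\les k\les x,\qquad \int_{r<t}k\,dy\les1 .
\]
An error is \emph{acceptable} if it is $O(m\,(r/t)^2k)$. In particular, $(r/t)^2\alpha b\,x$ and $(r/t)^{5/2}\alpha b^{1/2}x$ are acceptable. Note also that $r/t=b\xi$.

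\begin{proposition}\label{approx}
There is a smooth function $U$ in the cone such that $E[U]$ is acceptable, $|1-U^2|\les k$, and
\[
\int_0^t\big(U_t^2+(U-Q)_r^2+r^{-2}(U-Q)^2\big)\,r\,dr\to0 .
\]
If $\alpha\equiv0$, then $U=Q-\dot\ell^2x^2$, and the first two bounds persist under powers of $S$.
\end{proposition}

\begin{proof}
{\bf Step 1: The adiabatic profile.} One computes
\[
E[Q]=r^2\frac{\ddot\ell}\ell\,\Phi-\dot\ell^2\xi^2(\Phi+\Phi_y),\qquad \cL x^2=4x^2(3-4x)=\xi^2(\Phi+\Phi_y).
\]
Hence $U_0=Q-\dot\ell^2x^2$ satisfies
\[
E[U_0]=(r/t)^2(a-\alpha^2)\Phi-r^2\partial_t^2(\dot\ell^2x^2)+6Q\dot\ell^4x^4-2\dot\ell^6x^6 .
\]
We have $|\dot\ell|\les b$ and $|t^2\partial_t^2(\dot\ell^2)|\les b^2(m+\alpha)$. So the last three terms are $(r/t)^2O(b^2\Phi+b^2(m+\alpha)x)$, and
\begin{equation}\label{E0}
E[U_0]=-(r/t)^2\alpha^2\Phi+\text{acceptable}.
\end{equation}
If $\alpha\equiv0$ we are done, since $S\xi=(1-t\rho)\xi$. Otherwise we cancel the first term by the self-interaction of a wave of frequency $1/\ell$.

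{\bf Step 2: The profile of the wave.} Let $J(\xi)=O(\xi^2)$ be a nonzero real solution of $(\cL+\xi^2)J=0$. The function $K=\xi^{-2}(J_y-2QJ)$ solves $K_y+2TK=-J$. Therefore
\[
\partial_y\big[x^2(K^2+\xi^{-2}J^2)\big]=\tfrac32Q\Phi J^2-2Tx^2K^2 .
\]
The bracket vanishes at both ends, so $\int Q\Phi J^2\,dy>0$. We may thus normalize $J$ by
\begin{equation}\label{orth}
\int(3QJ^2-\xi^2\Phi)\,\Phi\,dy=0 .
\end{equation}
For $\xi\ge1$ we expand $J$ in Jost solutions (cf.\ \cite[Section 4]{KST}):
\[
\xi^{1/2}J=\sum_\pm e^{\pm i\xi}j_\pm(\xi),\qquad j_\pm''\pm2ij_\pm'=\Big(\frac{15}{4\xi^2}-\frac{24}{(1+\xi^2)^2}\Big)j_\pm .
\]
Here $j_\pm$ is bounded and $j_\pm^{(n)}=O(\xi^{-1-n})$ for $n\ge1$.

{\bf Step 3: The wave.} Let $\dot\phi=1/\ell$ and $B=\alpha b\,\ell^{1/2}e^{i\phi}$. Then $\dot B=(i/\ell+\vartheta)B$, where $t\vartheta$ is bounded together with its $s$-derivatives. Define
\[
W_1=\Re\Big[\chi(\xi)\ell^{-1/2}B(t)J+(1-\chi(\xi))\,\chi(4r/t)\,r^{-1/2}\sum_\pm B(t\pm r)j_\pm(\xi)\Big].
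\]
For $\ell\le r\le t/2$, Taylor's formula gives
\begin{equation}\label{freeze}
B(t\pm r)=B(t)e^{\pm i\xi}(1+O(b\xi^2)),\qquad \frac{1\pm\rho r}{\ell(t\pm r)}=\frac{1+O(r^2/t^2)}{\ell(t)} .
\end{equation}
In this region, with $B$ and $\dot B$ evaluated at $t\pm r$,
\begin{align*}
\Box_Q(r^{-1/2}Bj_\pm)&=r^{3/2}\Big[\mp\frac{2j_\pm'}\ell\Big((1\pm\rho r)\dot B-\frac i\ell B\Big)+B\,\partial_t^2j_\pm\Big]\\
&=r^{3/2}B\Big[\mp\frac{2\vartheta(t)j_\pm'}\ell+O(t^{-2})\Big].
\end{align*}
Inserting the first relation in \eqref{freeze}, this becomes
\[
(r/t)^2\alpha\big[\mp2t\vartheta\,e^{i\phi\pm i\xi}\xi^{-1/2}j_\pm'+O(b)\big].
\]
Derivatives of $\chi(4r/t)$ produce errors $O(\alpha b^{1/2})$ at $r\asymp t$, which are acceptable. For $\xi\le2$, the bracket in $W_1$ is $\alpha be^{i\phi}(J+bJ_1(s,\xi)+O(b^2))$. Here $J_1$ and the remainder vanish for $\xi\le1$, and the expansion may be differentiated in $s$ and $\xi$. Since $(\cL+\xi^2)J=0$, we conclude that
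\begin{equation}\label{E1}
\Box_QW_1=(r/t)^2\alpha\Re(e^{i\phi}F_1(s,\xi))+\text{acceptable},
\end{equation}
where $F_1$ and its $s$-derivatives are smooth and $O(\min(\xi^2,\xi^{-5/2}))$.

{\bf Step 4: The second order terms.} Put $F_2=3\alpha Q\xi^{-2}J^2$. Let $V_0,V_1,V_2$ be the solutions, vanishing to fourth order at $\xi=0$, of
\[
\cL V_0=3QJ^2-\xi^2\Phi,\qquad (\cL+n^2\xi^2)V_n=\xi^2F_n\quad(n=1,2).
\]
Since $\cL=\Phi^{-1}\partial_y\Phi^2\partial_y\Phi^{-1}$, the condition \eqref{orth} shows that $V_0$ and its first two $y$-derivatives are $O(x^2)$. For $n=1,2$ the function $\xi^{1/2}F_n$ is integrable at infinity. By variation of parameters, $V_n$ and its $(s,\xi)$-derivatives up to order two are $O(\xi^{-1/2})$. Set
\[
W_2=\alpha^2b^2V_0+\alpha b^2\Re\sum_{n=1,2}e^{in\phi}V_n,\qquad W=W_1+W_2,\qquad U=U_0+W .
\]
In $\Box_QW_2$, the terms in which at most one time derivative falls on the phase are $(r/t)^2O(\alpha b\,x(1+\xi)^{1/2})$, hence acceptable. The other terms cancel the explicit errors in \eqref{E0} and \eqref{E1}, as well as $6Q(\alpha b\cos\phi\,J)^2$. Next,
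\[
|W|\les\alpha b\,x(1+\xi)^{-1/2},\qquad |W-\alpha b\cos\phi\,J|\les\alpha b^2x(1+\xi)^{3/2}.
\]
It follows that the remaining error
\[
6(U_0^2-Q^2)W+6U_0W^2+2W^3-6Q(\alpha b\cos\phi\,J)^2
\]
is $O((r/t)^2\alpha b\,x)$. Finally, $|\nabla_{t,r}W|\les\alpha b\,\ell^{-1}(1+\xi)^{-1/2}$, so $W$ has energy $O(\alpha^2b)$ in the cone.
\end{proof}

\section{The evolution in the radial variable}\label{sec:side}

We now prove Proposition~\ref{exist}. Write $u=U+w$ and $\psi=r^{1/2}w$. Then \eqref{ym} becomes
\[
\psi_{rr}-\psi_{tt}=r^{-3/2}\cG,\qquad \cG=\tfrac{15}4w-6(1-U^2)w+6Uw^2+2w^3+E[U].
\]
We solve this with zero data on the axis:
\begin{equation}\label{fix}
w=\cT\cG,\qquad \cT f(t,r)=\frac1{2r^{1/2}}\iint_{\Delta(t,r)}f\,r'^{-3/2}\,dt'dr',
\end{equation}
where $\Delta(t,r)=\{0<r'<r-|t'-t|\}$. If $r<t$, this triangle lies in the cone and in $\{t'<2t\}$. We first truncate $6Uw^2+2w^3$ smoothly for $|w|$ above a small constant, so that its Lipschitz constant is at most $1$.

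{\bf Step 1: Existence.} For $A>0$ we have
\[
\cT(r^4e^{Ar})\le\tfrac4{63}r^4e^{Ar},\qquad \cT(r^6e^{Ar})\le A^{-2}r^4e^{Ar}.
\]
On a fixed triangle, $1-U^2=O(r^2)$ and $E[U]=O(r^4)$. As $\frac4{63}(\frac{15}4+1)<1$, the equation \eqref{fix} is a contraction in the norm $\sup r^{-4}e^{-Ar}|w|$ for large $A$. This gives a unique solution in the open cone.

{\bf Step 2: Away from the light cone.} Fix $(t,r_0)$ with $r_0\le(1-\kappa)t$. On $\Delta(t,r_0)$ the quantities $t',m,k$ are comparable to their values at time $t$, with constants depending on $\kappa$. Let $\bar w(r)$ be the supremum of $|w|$ on the slice of the triangle at radius $r$, and put
\[
\bar\cG=(\tfrac{15}4+C_\kappa k+C\bar w)\bar w+C_\kappa m(r/t)^2k,\qquad Y=r^{-1/2}\int_0^r(r-r')\bar\cG\,r'^{-3/2}dr'.
\]
Then $\bar w\le Y=O(r^4)$ and $Y_{yy}-\frac14Y=\bar\cG$. So $z=(t/r)^2Y$ satisfies $z_{yy}+4z_y\le C_\kappa[(k+(r/t)^2z)z+mk]$, and therefore
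\[
z\le C_\kappa\int_{-\infty}^y\big[(k+(r/t)^2z)z+mk\big]\,dy' .
\]
As long as $z\le1$, Gronwall's inequality gives $z\le C_\kappa m$. Since $m\to0$, a continuity argument shows that for small $t$
\begin{equation}\label{wbd}
|w|+|\cG|\le C_\kappa m\,(r/t)^2\qquad\text{if } r\le(1-\kappa)t .
\end{equation}

{\bf Step 3: Up to the light cone.} Let $K<\infty$ be the supremum of $|w|/m$ over some triangle, and take a point $(t,r)$ in it with $r\ge(1-\kappa)t$. In \eqref{fix} we use \eqref{wbd} where it applies. In the remaining strip, of width $\kappa t'$, we use $|\cG|\le C(K+1)m$. Since $|m_s|\le m/4$, we have $\int_0^{2t}m(t')t'^{-1/2}dt'\les m(t)t^{1/2}$. The result is $K\le C_\kappa+C\kappa K$. Fixing $\kappa$ small, we see that \eqref{wbd} holds in the whole cone for $t$ small. In particular, the truncation is inactive.

{\bf Step 4: Derivatives.} Differentiating \eqref{fix} gives
\[
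\psi_r\pm\psi_t=\int_0^r\cG(t\pm(r-r'),r')\,r'^{-3/2}\,dr' .
\]
By \eqref{wbd} this is $O(m(t)t^{-1/2})$ for the upper sign and $O(m(t-r)(t-r)^{-1/2})$ for the lower sign. Hence
\begin{equation}\label{wen}
\int_0^t(w_t^2+w_r^2+r^{-2}w^2)\,r\,dr\les\int_s^\infty m^2\,ds'\to0 .
\end{equation}
Suppose now that $\alpha\equiv0$. As $\cT$ commutes with dilations, the dilates of $w$ are fixed points of contractions which depend smoothly on the dilation parameter. So $S^jw$ exists and is locally $O(r^4)$. By induction on $j$, using $|w|\les m(r/t)^2\les k$,
\[
S^jw=\cT\big[(\tfrac{15}4+O(k))S^jw+O(m(r/t)^2k)\big].
\]
The preceding estimates apply to this equation and give \eqref{wbd} and \eqref{wen} for $S^jw$. The contribution of $\dot\ell^2x^2$ to both norms in Proposition~\ref{exist} is $O(b^2)$.

{\bf Step 5: Outside the cone.} In the open cone, $(1-u)/r^2$ and $\nabla_{t,r} u/r$ are locally bounded, so $u$ is an energy class solution there. Fix a small $t_0$. By \eqref{wen}, $(u,u_t)(t_0)$ has finite energy on $r<t_0$. Extend it to finite energy data on $(0,\infty)$ and solve \eqref{ym} backwards in time. By finite speed of propagation, this solution agrees with $u$ in the cone. It therefore concentrates no energy at positive times, and exists on $(0,t_0]$. By Proposition~\ref{approx} and \eqref{wen}, it is a one bubble solution with scale $\ell$. \qed

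\section{The Riccati identity}\label{sec:ric}

From now on $u$ has an outer bubble. Fix a smooth $Z(\xi)\ge0$, compactly supported in $(0,\infty)$ and positive where $|Q|\le0.9$. We call the convex hull of its support the \emph{core}. By the implicit function theorem we may change $\ell$ by a factor $1+o(1)$ so that
\begin{equation}\label{Z}
\int Z\eps\,dy=0 .
\end{equation}
The new $\ell$ is $C^1$, and differentiating \eqref{Z} gives $|\dot\ell|\les\|u_t\|_{L^2(r<t)}\to0$.

\subsection{The unknowns}
Let $R(t)\le t/2$ be a $C^1$ function with $|\dot R|\le1$, and let $\zeta=\chi(2r/R)$. In this section $\int$ stands for $\int_{r\le R}dy$. Define $\sigma(t)$, $\trho=\rho-\sigma$, $f$ and $\varphi$ by
\[
f=u_t-\sigma\Phi=\eps_t+\trho\,\Phi,\qquad \int\zeta x^2f=0,\qquad x^2\varphi=\int_{-\infty}^yx^2f\,dy'.
\]
With $D=\partial_y+2T=x^{-2}\partial_yx^2$, this says
\begin{equation}\label{phiy}
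D\varphi=\eps_t+\trho\,\Phi,\qquad \int\zeta_yx^2\varphi=0 .
\end{equation}
Put $P=r^{-2}(\eps_y-2Q\eps)$. Then $DP=r^{-2}\cL\eps$, and \eqref{ym} reads
\[
u_{tt}=DP-(6Q+2\eps)\eps^2r^{-2}.
\]
Differentiating $D\varphi=f$ in time, with $\Lambda=\dot\sigma+\sigma^2$, we obtain
\begin{gather}
\varphi_t=P+N,\qquad x^2N=\int_{-\infty}^yx^2G\,dy',\label{phit}\\
G=-\Lambda\Phi+\sigma^2(\Phi+\Phi_y)+\sigma\trho\,\Phi_y-2\rho\Phi\varphi-(6Q+2\eps)\eps^2r^{-2}.\label{G}
\end{gather}
These computations, and those below, are legitimate at finite energy. Indeed, $\sigma\in C^1$ by the equation, and $\eps,\varphi\in C_tH^1_{loc}\cap C^1_tL^2_{loc}$. Also $\eps$ and $r\varphi$ are bounded as $r\to0$, so the weight $x^2$ removes all boundary terms there. We will use
\begin{equation}\label{ints}
\int_{-\infty}^yx^2\Phi\,dy'=\tfrac23x^3,\qquad \int_{-\infty}^yx^2(\Phi+\Phi_y)\,dy'=x^3T .
\end{equation}

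The relevant quantities are $\omega=|\sigma|+1/R$ and
\begin{gather*}
M=\int\Big[(\zeta+|\zeta_y|)\frac{x^2\eps^2}{r^2}+\big(\zeta T+\zeta(r/R)^\gamma+|\zeta_y|\big)x^3\varphi^2\Big],\\
n^2=\int\frac{x\,\eps^2}{T+(r/R)^\gamma},\qquad \mu^2=\int_{R/2\le r\le R}(\eps^2+\eps_y^2+r^2f^2)\,dy,\\
\cR=\frac{\mu\omega}R+n^2\omega^2+\ell^2\omega^4,\qquad e_*=\ell\Big(|\rho|+\frac1R\Big)M^{1/2}+\frac\mu R .
\end{gather*}
We work under the hypothesis
\begin{equation}\tag{H}
t\le\eta,\qquad \ell\le\eta R,\qquad |\eps|\le\eta\,(r/R)^\gamma\ \text{ for }\ell\le r\le R .
\end{equation}
Until the end of the proof of Lemma~\ref{ric}, $o(1)$ denotes a quantity which tends to zero with $\eta$. By Cauchy-Schwarz, $\ell|\sigma|+\ell x^{1/2}|\varphi|\les\|u_t\|_{L^2(r<t)}$. Since $x^2r^{-2}=\Phi/(4\ell^2)$, it follows that
\begin{equation}\label{small}
\ell(|\rho|+\omega)+n+\ell^2M=o(1),\qquad \mu\les1 .
\end{equation}
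By \eqref{phiy}, $|\varphi|\les\mu/R$ for $R/2\le r\le R$. We also have
\[
\int x|\eps|\les n,\qquad \int\zeta\Phi|\eps|\les\Big(\int\zeta\Phi\eps^2\Big)^{1/2}\les\ell M^{1/2}.
\]

\subsection{The identity}

\begin{lemma}\label{ric}
Suppose that {\rm(H)} holds on a time interval, with $\eta$ small. Then
\begin{equation}\label{rough}
\trho^2\les M,\qquad |\Lambda|\les M+|\sigma|M^{1/2}+\cR .
\end{equation}
Moreover, there are $C^1$ functions $\Theta,\Omega=O(n)$ and $\cC=O(nM^{1/2})$ such that, with $\cJ=e^\Omega(\sigma-\cC)$,
\begin{gather}
\rho+\dot\Theta=\sigma+O(e_*),\label{r1}\\
\dot\cJ+e^\Omega\sigma^2=-\Pi+O(\cR),\qquad \Pi\asymp M .\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
We write $\equiv$ for equality modulo terms bounded by a constant times
\[
o(1)M+\cR+(\omega n+\ell\omega^2)M^{1/2}.
\]
For any $\kappa>0$ such terms are at most $\kappa M+C_\kappa\cR$, once $\eta$ is small.

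{\bf Step 1: The equation for $\sigma$.} Let $M_0=\int\zeta Tx^3\varphi^2$. Differentiating \eqref{Z} and using \eqref{phiy} gives
\[
\trho\int(Z\Phi+Z_y\eps)=\int(2TZ-Z_y)\varphi-\sigma\int Z_y\eps .
\]
Hence $\trho^2\les M_0+o(1)M$. Next, differentiating the second relation in \eqref{phiy} yields
\begin{equation}\label{mean}
\int\zeta x^2G=-\int\zeta_yx^2N=O(\mu R^{-2}).
\end{equation}
Insert \eqref{G} and \eqref{ints}, and put $I=\int\zeta x^2\Phi\varphi=O(M^{1/2})$. We obtain first the bound for $\Lambda$ in \eqref{rough}, and then
\[
\tfrac23\Lambda+\sigma(\tfrac23\trho+2I)\equiv-2\trho I-\int\zeta x^2(6Q+2\eps)\eps^2r^{-2}.
\]
Define $\Theta=\frac32\int\zeta x^2\eps$ and $\Omega=3\int\zeta Qx^2\eps$. By \eqref{phiy} and \eqref{ints},
\[
\dot\Theta=-\trho+O(e_*),\qquad \tfrac23\dot\Omega=\tfrac23\trho+2I+O(e_*).
\]
The first relation is \eqref{r1}. As $\sigma e_*\equiv0$, the second gives
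\begin{equation}\label{s1}
\tfrac23(\Lambda+\sigma\dot\Omega)\equiv-2\trho I-\int\zeta x^2(6Q+2\eps)\eps^2r^{-2}.
\end{equation}
The right side has no sign, and we now correct it by time derivatives. For this we note that \eqref{phit}--\eqref{ints}, \eqref{rough} and the monotonicity of $\zeta$ imply
\begin{equation}\label{Nbd}
\zeta x^2|N|\les M+|\sigma|M^{1/2}+\cR+\sigma^2\zeta x^3T .
\end{equation}

{\bf Step 2: The main correction.} From \eqref{phiy} and \eqref{phit},
\[
\partial_t(\varphi\eps)=\tfrac12\partial_y(\varphi^2+\eps^2r^{-2})+2T\varphi^2+(1-2Q)\eps^2r^{-2}-\trho\,\Phi\varphi+\eps N .
\]
For a small constant $\delta$, fixed before $\eta$, set
\[
\cC_1=2\int x^2w\,\varphi\eps,\quad w=\zeta gg_1,\quad g=\frac{\xi^2}{\xi^2+\delta^2},\quad g_1=1-\delta Q-\frac\delta2\Big(\frac rR\Big)^\gamma .
\]
Since $x\le g\le\delta^{-2}x$, we have $|\cC_1|\les nM^{1/2}$. By \eqref{Nbd}, $\int x^2w\,\eps N\equiv0$. Also $\int(x^2w)_t\varphi\eps\equiv0$, because
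\[
|(x^2w)_t|\les|\rho|\zeta x^3T+R^{-1}(|\zeta_y|+\zeta(r/R)^\gamma)x^3 .
\]
Integrating by parts in $y$ and combining with \eqref{s1}, we get
\begin{equation}\label{s2}
\tfrac23(\Lambda+\sigma\dot\Omega)-\dot\cC_1\equiv-\int x^2\Big[(2Tw-w_y)\varphi^2+(|\zeta_y|gg_1+\zeta H)\frac{\eps^2}{r^2}+2\trho(\zeta-w)\Phi\varphi\Big],
\end{equation}
where
\[
H=(1-g)(6Q-2gg_1)+\delta g\big[7Q^2-1+(3Q+\tfrac\gamma2)(r/R)^\gamma\big]+2\eps .
\]
We examine the three terms, with constants independent of $\delta$. Since $g_y=2g(1-g)\le gT$,
\[
2Tw-w_y\ge\tfrac12x\big(|\zeta_y|+\zeta T+\delta\gamma\zeta(r/R)^\gamma\big).
\]
Since $|\zeta-w|\les\delta\zeta x^{-1/2}$, the term containing $\trho$ is $O(\delta M_0)+o(1)M$. It remains to consider $H$. For $\xi\le\delta^2$ we have $2\eps\ge-4-o(1)$, whence $H\ge1$. For $\xi\ge\delta^2$ we have $\eps=o(1)$. The square bracket in $H$ is at least $1$ when $|Q|\ge0.9$. The first term of $H$ is at least $3(1-g)$ when $Q\ge0.9$, and is $O(\delta^2)$ when $Q\le0.9$. Thus
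\[
H\ge\delta/2\ \text{ if }|Q|\ge0.9,\qquad H\ge-C\delta\ \text{ if }|Q|\le0.9 .
\]

{\bf Step 3: The correction in the core.} By \eqref{Z}, the function $F=\int_{-\infty}^yZ\eps\,dy'$ is supported in the core, and $|F|\les\min(n,\ell M^{1/2})$. Put $\cC_2=\int F\xi^2\Phi^{-1}\varphi=O(nM^{1/2})$. As $r^2P/\Phi=\partial_y(\eps/\Phi)$,
\[
\int F\xi^2\Phi^{-1}P=-\ell^{-2}\int Z\Phi^{-1}\eps^2 .
\]
By \eqref{Nbd}, $\int F\xi^2\Phi^{-1}N\equiv0$. Using \eqref{phiy} and an integration by parts in $F_t$, we find
\[
\|\partial_t(F\xi^2/\Phi)\|_{L^2(dy)}\les M_0^{1/2}+|\trho|+|\rho|\ell M^{1/2}.
\]
Hence
\begin{equation}\label{s3}
\dot\cC_2\equiv-\ell^{-2}\int Z\Phi^{-1}\eps^2+O(M_0).
\end{equation}

{\bf Step 4: Conclusion.} Add $\delta^{1/2}$ times \eqref{s3} to \eqref{s2}. For small $\delta$, the first term of \eqref{s3} outweighs the negative part of $H$, and the term $O(\delta^{1/2}M_0)$ is absorbed by $(2Tw-w_y)\varphi^2$. With $\cC=\frac32(\cC_1-\delta^{1/2}\cC_2)$ we obtain
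\[
\dot\sigma+\sigma^2+\sigma\dot\Omega-\dot\cC\equiv-\Pi_0,\qquad \Pi_0\asymp M .
\]
Finally, $|\dot\Omega|\les M^{1/2}+\mu/R$, so $\dot\Omega\,\cC\equiv0$. Multiplying by $e^\Omega$ gives \eqref{r2}.
\end{proof}

\subsection{Removal of the hypothesis}
By \eqref{small}, $\cR\le\kappa\sigma^2+C_\kappa R^{-2}$ for small $\eta$. So \eqref{r2} implies
\[
\dot\cJ+c(\cJ^2+\sigma^2+M)\le CR^{-2}.
\]
Suppose that (H) holds on an interval of length comparable to $R$. Multiply by the square of a cutoff in time, integrate by parts, and absorb the term linear in $\cJ$. On the middle half of the interval this gives
\begin{equation}\label{crude}
\int(\sigma^2+M)\,dt\les R^{-1}.
\end{equation}

\begin{lemma}\label{decay}
As $t\to0$, $\ \sup_{\ell\le r\le t}(t/r)^\gamma|\eps|\to0$.
\end{lemma}

\begin{proof}
Fix $\eta$ so that \eqref{crude} is available. For small $t_*$, let $\delta_*$ be the supremum of $|\eps|$ over $\ell(t)\le r\le t\le2t_*$. It tends to zero with $t_*$. For the constant radii $R=2^{-j}t_*/100$, $j\ge0$, let $I_R=\{|t-t_*|\le t_*/2-8R\}$. We claim that
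\begin{equation}\label{ind}
|\eps|\le C_1(r/R)^{1/6}\qquad\text{for } t\in I_R,\ \ell(t)\le r\le R,
\end{equation}
with $C_1$ independent of $R$ and $t_*$. The claim implies $|\eps|\le(C_1\delta_*)^{1/2}(r/R)^\gamma$, and the lemma follows by taking $j=0$.

For small $R$ the claim is vacuous. Assume it for $R$, and let $t\in I_{2R}$ and $\ell(t)\le r\le2R$. If $r\ge\eta R/4$, the bound $|\eps|\le\delta_*$ suffices. Otherwise, since $\dot\ell\to0$ and $C_1\delta_*\le\eta^2$ for small $t_*$, (H) holds on $[t-2R,t+2R]$. Thus \eqref{crude} holds on $[t-R,t+R]$.

At each time, $\int(\eps_t^2+\eps_r^2)\,dr\les1/r$ over $[r/2,2r]$. Hence the oscillation of $\eps$ on a square of side $d\le r/2$ about $(t,r)$ is $O((d/r)^{1/2})$. If $|\eps(t,r)|=z$, then $|\eps|\ge z/2$ on a square of side $cz^2r$, where $x\asymp1$ and $\zeta=1$. So $z^6/r\les\int M\,dt\les1/R$. This is \eqref{ind} for $2R$.
\end{proof}

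From now on $R=t/2$. By Lemma~\ref{decay}, (H) holds with $\eta\to0$ as $t\to0$. By \eqref{crude} and \eqref{rough},
\[
\int_t^{2t}(\sigma^2+\rho^2+M+|\dot\sigma|)\,dt'\les t^{-1}.
\]
This proves \eqref{slow}, and also
\begin{equation}\label{sig}
|\sigma|\les t^{-1},\qquad |\Lambda|\les M+t^{-2}.
\end{equation}

\section{The self-similar region}

To complete the proof of Proposition~\ref{system}, we must show that the errors in Lemma~\ref{ric} are square integrable in $s$. The function $v=1+u$ solves
\begin{equation}\label{veq}
r^2v_{tt}-v_{yy}+4v=2v^2(3-v).
\end{equation}
Set $\mu_\kappa(t)^2=\int_{\kappa t}^{t/2}(v_t^2+v_r^2+r^{-2}v^2)\,r\,dr$.

\begin{lemma}\label{selfsim}
We have $\mu_\kappa\in L^2$ for every $\kappa>0$, and $b^2\in L^2$.
\end{lemma}

\begin{proof}
Let $\psi=r^{1/2}v$, $t_\pm=t\pm r$, $\partial_\pm=\partial/\partial t_\pm$ and $z=t_-/t_+$. In the region $\kappa t\le r\le t$, \eqref{veq} gives $|\partial_+\partial_-\psi|\le C_\kappa|\psi|/t_+^2$. Put
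\[
e_+=(\partial_+\psi)^2+\psi^2/t_+^2,\qquad e_-=(\partial_-\psi)^2,\qquad g=e^{-A\sqrt z}.
\]
If $A$ is large in terms of $\kappa$, then by Cauchy-Schwarz
\[
\partial_-(ge_+)-\partial_+(ge_-)\le-\frac g{t_+}\,(z^{-1/2}e_++z^{1/2}e_-).
\]
Integrate over the part of the region where $t_1<t_+<t_0$. The boundary terms on $r=\kappa t$ and on $t_+=t_1$ have the favorable sign. Those on $r=t$ and on $t_+=t_0$ are bounded uniformly in $t_1$ by the energy identity, since $v\to0$ on $r=t$. Letting $t_1\to0$ gives $\mu_\kappa\in L^2$.

Next, let $\chi_*\ge0$ be a bump function equal to $1$ on $[t_*/2,2t_*]$ and supported in $[t_*/4,4t_*]$. The function
\[
\Xi(t,r)=r^2\int_{-1}^1\chi_*(t+rz)(1-z^2)^{3/2}\,dz
\]
is nonnegative, and solves \eqref{veq} with zero right side. Test \eqref{veq} against $\Xi\zeta_*\,dy\,dt$, where $\zeta_*=\chi(100r/t_*)$:
\[
\iint2v^2(3-v)\,\Xi\zeta_*\,dy\,dt=-\iint v\,(2\Xi_y\partial_y\zeta_*+\Xi\,\partial_y^2\zeta_*)\,dy\,dt .
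\]
The integrand on the left is nonnegative, and by \eqref{slow} the region $r\asymp\ell$ contributes at least $ct_*\ell(t_*)^2$. The right side is $O(t_*^2\int_{t_*/5}^{5t_*}\mu_\kappa\,dt)$ with $\kappa=10^{-3}$. So $b^2$ is bounded by a local average of $\mu_\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{system}]
Let $m=\mu_{\kappa/2}+b^2$, a bounded function in $L^2$. By \eqref{sig} and \eqref{phiy},
\begin{equation}\label{outer}
\int_{\kappa R\le r\le R}(\eps^2+\eps_y^2+r^2\varphi^2+r^2\varphi_y^2)\,dy+\mu^2\le C_\kappa m^2 .
\end{equation}
The weight in $n^2$ is at most $C(\ell^2+r^2(R/r)^\gamma)x^2r^{-2}$. Splitting the integral at $r=\kappa R$ gives $n^2\le C\kappa t^2M+C_\kappa m^2$ for small $t$. Using also \eqref{small}, \eqref{rough} and \eqref{sig}, we deduce
\begin{equation}\label{errs}
t^2\cR+t|\cC|+te_*+t^2e_*|\cC|\le C\kappa^{1/2}t^2M+C_\kappa m .
\end{equation}
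Now define
\[
L=\ell e^\Theta,\qquad q=L\cJ,\qquad \tau=\int_0^te^{-\Omega}\,dt',\qquad \pi=\tau^2e^\Omega\Pi\asymp t^2M .
\]
Note that $\Theta,\Omega\to0$. By \eqref{r1} and \eqref{r2},
\begin{align*}
L_\tau&=q+e^\Omega L\,(\cC+O(e_*)),\\
q_\tau&=e^\Omega L\,\big[-\Pi+O(\cR+|\sigma\cC|+e_*|\sigma|+e_*|\cC|)\big].
\end{align*}
In view of \eqref{sig} and \eqref{errs}, this is \eqref{sys} with the required bounds.
\end{proof}

\section{Local energy decay}\label{sec:led}

It remains to prove Proposition~\ref{cost}. For a one bubble solution, $\sup_{r\le t}|\eps|\to0$. Put $\psi=r^{3/2}\varphi$ and $p=r^{3/2}P$. We have
\[
(\partial_y-2Q)\Phi=0,\qquad (\partial_y-2Q)D=\partial_y^2+2\partial_y-2T^2 .
\]
Hence \eqref{phiy} and \eqref{phit} give
\begin{equation}\label{wave}
\psi_t=p+r^{3/2}N,\qquad p_t=\psi_{rr}-V\psi-2\rho r^{-1/2}\Phi\eps,\qquad V=\frac{\frac34+2T^2}{r^2}.
\end{equation}
With $\ell_0=\la\ell\ra$, we use the multiplier
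\[
X=1-(1+r/\ell_0)^{-\gamma}+R^{-\gamma}\big((r+\ell_0)^\gamma-\ell_0^\gamma\big).
\]
It is concave in $r$ and vanishes at $r=0$, so $(XV)_r\le-XV/r$. For $r\le R$,
\[
X\asymp\frac r{r+\ell},\qquad X_r\asymp\frac1{r+\ell}\Big[\Big(\frac\ell{r+\ell}\Big)^\gamma+\Big(\frac{r+\ell}R\Big)^\gamma\Big],\qquad |X_t|\les\frac Xt .
\]
Define
\[
\cM=\int_0^R\zeta X\psi_rp\,dr,\qquad \cE=\int_0^R\big[X_r(p^2+\psi_r^2)+Xr^{-3}\psi^2\big]\,dr .
\]
The energy bound gives $|\cM|\les1$ and $\cE\les1/\ell$.

We use Hardy's inequality $\int W\Gamma^2dy\les\int W\Gamma_y^2dy$. It is valid when the weight $W$ decays exponentially in $y$ away from a place where $\Gamma$ vanishes or has mean zero. Taking $\Gamma=\eps/\Phi$ and $W=X_r\Phi^2$, and recalling \eqref{Z}, we get
\begin{equation}\label{hardy}
\int_{r\le R}X_r\eps^2\,dy\les\cE,\qquad\text{and hence}\qquad \ell M\les\cE .
\end{equation}
For $r\le\kappa R$ we have $X\les\kappa^{1/2}RX_r$. Together with \eqref{outer} this shows
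\begin{equation}\label{Mbd}
|\cM|+t\int_0^R|(\zeta X)_t\psi_rp|\,dr\le C\kappa^{1/2}t\cE+C_\kappa m^2 .
\end{equation}

Now differentiate $\cM$ using \eqref{wave}. The computation is justified by mollifying in $r$ and cutting off near $r=0$; the cutoff errors vanish in the limit because $X=O(r)$. We obtain
\begin{align*}
\dot\cM={}&\frac12\int_0^R\big[-(\zeta X)_r(p^2+\psi_r^2)+(\zeta XV)_r\psi^2\big]dr+\int_0^R(\zeta X)_t\psi_rp\,dr\\
&-2\rho\int_0^R\zeta Xr^{-1/2}\Phi\eps\psi_r\,dr+\int_0^R\zeta Xp\,\partial_r(r^{3/2}N)\,dr .
\end{align*}
By \eqref{outer}, the first term is at most $-c\cE+C_\kappa m^2/t$. The second is covered by \eqref{Mbd}. Since $X\Phi\les\ell X_r$, the third is $O(|\rho|\ell\,\cE)=o(1)\cE$ by \eqref{hardy}. The fourth is bounded by
\[
C\cE^{1/2}\Big(\int_{r\le R}\varpi\,(N^2+N_y^2)\,dy\Big)^{1/2},\qquad \varpi=\frac{r^2X^2}{X_r}.
\]
Here $\varpi\asymp r^4/\ell$ for $r\le\ell$, and $\varpi\asymp r^3\min(\xi^\gamma,(R/r)^\gamma)$ for $r\ge\ell$. We apply Hardy's inequality to $\Gamma=x^2N$ with $W=\varpi x^{-4}$. On $r\le\ell$ we use that $\Gamma$ vanishes at the origin, and on $r\ge\ell$ we use \eqref{mean}. This gives
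\[
\int_{r\le R}\varpi\,(N^2+N_y^2)\,dy\les\int_{r\le R}\varpi G^2\,dy+\mu^2/t .
\]
By \eqref{G}, \eqref{rough} and \eqref{sig},
\[
G^2\les\Phi^2(M^2+t^{-4})+\rho^2\Phi^2\varphi^2+\eps^4r^{-4}.
\]
As $\int\varpi\Phi^2dy\les\ell^3$, the first term contributes $O(\ell^3M^2+b^3/t)$, and $\ell^3M^2=o(1)\cE$ by \eqref{small} and \eqref{hardy}. As $\varpi\Phi^2\les\ell^2rX$, the second contributes $O(\rho^2\ell^2\cE)=o(1)\cE$. By Lemma~\ref{decay} and $\sup|\eps|\to0$, we have $\varpi r^{-4}\eps^2=o(1)X_r$. So the third contributes $o(1)\cE$ as well, by \eqref{hardy}. Altogether, for small $\kappa$ and $t$,
\[
\dot\cM+c\,\cE\le C_\kappa(m^2+b^3)/t ,
\]
with $c>0$ independent of $\kappa$.

Multiply this by $\theta(s-s_1)$ and integrate in $t$ over $s\ge s_0$. All integrals converge if $A$ is large. After an integration by parts, the term containing $\theta'$ is absorbed by means of \eqref{Mbd}, provided $\kappa$ is small in terms of $A$. Since $\cE\,|dt|\gtrsim b\pi\,ds$, we arrive at
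\[
\la b\pi\ra\les\la m^2\ra+\la b^3\ra+e^{-As}.
\]
Here $\la b^3\ra\les b^3$ by \eqref{slow}, and $d=\la m^2\ra+e^{-As}$ belongs to $L^1$. This proves Proposition~\ref{cost}, and completes the proof of Theorem~\ref{main}. \qed

\end{document}
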